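\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sg}{\boldsymbol{\sigma}}

\begin{document}

\title[Waves of unbounded height]{Modulational instability and waves of unbounded height in the Benjamin--Bona--Mahony equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We follow the modulational instability of the Benjamin--Bona--Mahony equation beyond its weakly nonlinear stage. We show that a small periodic traveling wave, whose wave number exceeds $\sqrt3$ and avoids an explicit discrete set, has arbitrarily small, compactly supported perturbations that grow to any prescribed height. Consequently, a generic localized perturbation produces an unbounded solution. The proof constructs a slowly focusing solution of Whitham's modulation equations in their elliptic regime, and an exact solution that follows it in spite of the instability.
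\end{abstract}

\maketitle

\section{Introduction}

We ask what becomes of an unstable wave train of the Benjamin--Bona--Mahony (BBM) equation \cite{BBM}
\[
u_t-u_{xxt}+u_x+(u^2)_x=0,\qquad x,t\in\R.
\]
Taking $1+2u$ as the unknown, we work with
\begin{equation}\label{E:bbm}
u_t-u_{xxt}+uu_x=0,
\end{equation}
which is invariant under $u(x,t)\mapsto\beta u(x,\beta t)$. The state of rest is now $u=1$. For $k>0$ and small $a\neq0$, there is a periodic traveling wave $u=\phi(kx-\omega t)$ with mean one and $\phi(\theta)=1+a\cos\theta+O(a^2)$. Hur and Pandey found that it is unstable to slow modulations when $k>\sqrt3$. We use their result in the following form.

\begin{theorem}[{\cite[Sections 2 and 4.1]{HP}}]\label{thm:HP}
Let $k>\sqrt3$ and let $a\neq0$ be sufficiently small. As the Floquet exponent $\xi$ tends to zero, the three eigenvalues near the origin of the linearization about $\phi$, in the frame of the wave, have the form $i\xi(\mu_j+O(\xi))$. One of the numbers $\mu_j$ is real, and the other two are non-real complex conjugates.
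\end{theorem}

This is the analogue for \eqref{E:bbm} of the Benjamin--Feir instability of Stokes waves \cite{BF,BrM,NS,BMV}. See \cite{Haragus,Johnson} for earlier work on BBM waves. Much of the interest in the instability lies in its outcome. In the laboratory, modulations grow and may then recede \cite{LYRF}. In the ocean, they are a proposed cause of rogue waves \cite{KP}. Does the instability saturate, and how high a wave can it build?

Jin, Liao and Lin \cite{JLL} passed from spectral to nonlinear instability for a class of equations that includes \eqref{E:bbm}, and Chen and Su \cite{CS} did so for small Stokes waves in deep water. These results show that the perturbation reaches a small fixed size. Much more is known for the integrable nonlinear Schr\"odinger (NLS) equation. There the long time behavior has been described for a class of localized perturbations \cite{BiM}, and explicit solutions amplify the background by an arbitrarily large factor \cite{AAS,BLM}. But NLS approximates \eqref{E:bbm} only while the amplitude is small, so it cannot decide the question for a fixed wave.

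We show that there is no saturation. Solutions of \eqref{E:bbm} with data in $\phi(k\cdot)+H^m(\R)$, $m\geq1$, exist for all time; see Section~\ref{sec:proof}. Let
\[
k_j=\sqrt{j^2-1}+\sqrt{j^2-4},\qquad j=3,4,\dots,
\]
so that $k_3=5.06\dots$ and $k_j\to\infty$.

\begin{theorem}[Unbounded amplification]\label{thm:main}
Let $k>\sqrt3$ be different from every $k_j$, and fix a sufficiently small $a\neq0$. For every $R\geq1$ and every integer $m\geq1$ there is $C>0$ with the following property. For all sufficiently small $\eps>0$, there is $v_0\in C_c^\infty(\R)$ with $\|v_0\|_{H^m}\leq C\eps$ such that the solution of \eqref{E:bbm} with $u(x,0)=\phi(kx)+v_0(x)$ satisfies
\[
\sup_{0\leq t\leq C\eps^{-2}}\|u(\cdot,t)\|_{L^\infty}>R.
\]
\end{theorem}

We stress that the wave is fixed before $R$ is chosen.

\begin{corollary}[Generic and subharmonic perturbations]\label{cor:generic}
Let $\phi$ and $m$ be as in Theorem~\ref{thm:main}.
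\begin{itemize}
\item[(i)] For all $v_0$ in a dense $G_\delta$ subset of $H^m(\R)$, the solution with $u(x,0)=\phi(kx)+v_0(x)$ satisfies $\limsup_{t\to\infty}\|u(\cdot,t)\|_{L^\infty}=\infty$.
\item[(ii)] Given $R,\eps>0$, for every sufficiently large integer $j$ there is a perturbation of period $2\pi j/k$, with $H^m$ norm over one period less than $\eps$, for which $\|u(\cdot,t)\|_{L^\infty}$ exceeds $R$ at some positive time.
\end{itemize}
\end{corollary}

In contrast, the periodic waves of the Korteweg--de Vries equation are nonlinearly stable to localized perturbations, up to a modulation of the phase \cite{BdR}. To our knowledge, Theorem~\ref{thm:main} is the first result on unbounded amplification by modulational instability in a non-integrable equation. It concerns \eqref{E:bbm}, which of course ceases to model water waves at large heights. We obtain no rate of growth in (i), and we leave the wave numbers $k_j$ open.

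\medskip

The proof has two parts. The first, in Section~\ref{sec:focus}, concerns Whitham's equations \cite{Whitham} for the wave number, amplitude and mean. They have one real characteristic speed and two complex ones. Because of the complex pair, the wave number and the relative amplitude may be prescribed along a real characteristic, and the mean is then determined by a Pfaffian equation. That equation is not integrable (Lemma~\ref{lem:whitham}). Each small loop in the wave number and the amplitude therefore multiplies the mean by a factor greater than one. We traverse many loops, on geometrically shrinking scales. The wave train keeps nearly its original shape but is magnified. Growth caused by non-integrable eigenfields was found, for hyperbolic $3\times3$ systems, by Joly, M\'etivier and Rauch \cite{JMR}.

The second part, in Sections~\ref{sec:estimate} and~\ref{sec:proof}, produces an exact solution near the modulated wave. For NLS type equations, Whitham's equations have been justified for analytic data and short slow times \cite{DS,BKS}, and in the hyperbolic case \cite{BKZ}. Here they are ill-posed and are needed for a long slow time, during which errors in the Cauchy problem grow exponentially. We therefore leave the initial data free, and solve the linearized equation in space-time with only a polynomial loss. This is a solvability statement in the spirit of \cite{DH}. We prove it by a positive commutator, following Mourre \cite{Mourre} and, for periodic operators, G\'erard and Nier \cite{GN}. The category argument for (i) follows Hani \cite{Hani}.

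\subsubsection*{Notation}
We write $\langle f\rangle$ for the mean of a $2\pi$-periodic function of $\theta$. Let $\M=(1-\partial_x^2)^{-1}$, which is convolution with $\frac12e^{-|x|}$, and let $\Omega(k)=k/(1+k^2)$. Primes denote derivatives of functions of one variable.

\section{Periodic traveling waves and their modulations}\label{sec:waves}

A traveling wave with speed $c=\omega/k$ solves
\begin{equation}\label{E:profile}
\tfrac12\phi^2-c(1-k^2\partial_\theta^2)\phi=\text{constant}.
\end{equation}
By \cite[Lemma 2.1]{HP} and scaling, there are even solutions of mean one, analytic in $k$ and in small $a$, with
\begin{equation}\label{E:stokes}
\phi=1+a\cos\theta+\frac{1+k^2}{12k^2}a^2\cos2\theta+O(a^3),\quad
c=\frac1{1+k^2}+\frac{a^2}{24k^2}+O(a^4).
\end{equation}
Changing the sign of $a$ shifts $\theta$ by $\pi$, so we take $a>0$. Let
\[
L=c(1-k^2\partial_\theta^2)-\phi .
\]

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
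For small $a>0$, the kernels of $L\partial_\theta$ and $\partial_\theta L\partial_\theta$ on periodic functions are spanned by $1$ and $\phi$. Hence the range of $\partial_\theta L$ is the orthogonal complement of $1$ and $\phi$.
\end{lemma}

\begin{proof}
We show that if $\langle v\rangle=0$ and $Lv$ is constant, then $v$ is a multiple of $\phi'$. At $a=0$ such $v$ are spanned by $\cos\theta$ and $\sin\theta$. For small $a$, there is therefore at most one odd solution, up to a factor, and it is $\phi'$. A nonzero even solution would be a multiple of some $v=\cos\theta+O(a)$. Differentiating \eqref{E:profile} in $a$ and pairing with $v$ would give $(\partial_ac)\langle v(1-k^2\partial_\theta^2)\phi\rangle=0$, contrary to \eqref{E:stokes}. The last assertion is the Fredholm alternative.
\end{proof}

Multiplying $\phi$ and $c$ by $\beta>0$ gives the waves of mean $\beta$. Define the wave action $N$ and the energy $H$ by
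\[
\tfrac12\langle\phi^2+k^2\phi'^2\rangle=\tfrac12\beta^2+kN,\qquad H=\tfrac16\langle\phi^3\rangle.
\]
We parametrize the waves by
\[
U=(k,\nu,b),\qquad \nu=N/\beta^2,\quad b=\log\beta,
\]
and write $\phi(\theta;U)$ and $\omega(U)$. The shape of the wave is fixed by $(k,\nu)$, and $a^2=4\Omega\nu+O(\nu^2)$. Whitham's equations are
\begin{equation}\label{E:avg}
\begin{gathered}
k_T+\omega_X=0,\qquad \beta_T+\tfrac12\langle\phi^2\rangle_X=0,\\
(\tfrac12\beta^2+kN)_T+\langle\tfrac13\phi^3-ck^2\phi'^2\rangle_X=0.
\end{gathered}
\end{equation}

\begin{lemma}[Modulation equations]\label{lem:whitham}
System \eqref{E:avg} is equivalent to
\begin{equation}\label{E:whitham}
U_T+e^bA(k,\nu)U_X=0,
\end{equation}
with $A$ analytic for small $\nu>0$. If $k>\sqrt3$ and $\nu>0$ is small, then $A$ has one real eigenvalue $\lambda_0=1+O(\nu)$ and two non-real eigenvalues $\lambda_\pm$. A left eigenvector for $\lambda_0$ is $db+\mathfrak p\,dk+\mathfrak q\,d\nu$, where
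\begin{equation}\label{E:curl}
\partial_\nu\mathfrak p-\partial_k\mathfrak q=\frac{2(5k^4-2k^2-15)}{3k(k^2+3)^4}\,\nu+O(\nu^2)>0.
\end{equation}
\end{lemma}

The computation is in Appendix~\ref{app:curl}.

\section{Focusing modulations}\label{sec:focus}

Let $\phi_0$ be the wave in Theorem~\ref{thm:main}, with parameters $(k_0,\nu_0,0)$. We may assume that $\frac12<\phi_0<\frac32$ and $|\lambda_0|<\frac32$. Fix $m$ and $R$, and put $V=100R$.

\subsubsection*{Notation}
The remaining parameters are chosen in this order: a large integer $n$ depending on $m$; a large $K$; a small $\delta$; a number $s_1$; and a small $\eps$. Constants in bounds of the form $C\delta$ are independent of $\delta$, $s_1$ and $\eps$. In a bound $\eps^{-C}$, the exponent depends at most on $m$, and in particular not on $n$. Other constants are absorbed in such bounds by taking $\eps$ small.

\subsection{A solution of Whitham's equations}
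Let $\chi(s)=\pi^{-1/2}\int_{-\infty}^se^{-r^2}dr$ and $\m(s)=\min(1,e^{4\operatorname{Re}s})$. Define a path $\Gamma=(k_*,\nu_*,b_*)$ by
\[
k_*=k_0+\delta\chi(s)\cos s,\qquad \nu_*=\nu_0+\delta\chi(s)\sin s,\qquad
b_*=-\int_{-\infty}^s(\mathfrak pk_*'+\mathfrak q\nu_*'),
\]
where $\mathfrak p,\mathfrak q$ are evaluated at $(k_*,\nu_*)$. On any fixed horizontal strip, $\Gamma$ is holomorphic for small $\delta$ and $|\Gamma'|\leq C\delta\m$. Let $\gamma_0>0$ be the value of \eqref{E:curl} at $(k_0,\nu_0)$. Expanding $\mathfrak p$ and $\mathfrak q$ to first order, we find for real $s$ that
\[
b_*(s)=O(\delta)+\big(\tfrac12\gamma_0\delta^2+O(\delta^3)\big)\max(s,0).
\]
Thus $\kappa(s):=e^{b_*(s)}$ satisfies $\kappa\geq\frac12$ and tends to infinity. Let $s_1$ be the first point at which $\kappa(s_1)=4R$.

Put $\lambda_*=\lambda_0(k_*,\nu_*)$, and introduce coordinates $(s,\eta)$ by
\[
dT=\frac{e^{-s}}{\kappa(s)}\,ds,\qquad X=\eta e^{-s}-\int_s^\infty\lambda_*(r)e^{-r}dr.
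\]
Then $\partial_X=e^s\partial_\eta$ and $\partial_T=\kappa e^s(\partial_s+(\eta-\lambda_*)\partial_\eta)$, so \eqref{E:whitham} becomes
\begin{equation}\label{E:polar}
U_s+\big(\eta-\lambda_*+e^{b-b_*}A(k,\nu)\big)U_\eta=0.
\end{equation}
If $U=\Gamma$ on $\eta=0$, then that curve is characteristic, and the definition of $b_*$ is exactly the compatibility condition along it.

For $s_*\leq\infty$, let $\Sigma(K,\rho)$ be the set of $(s,\eta)\in\mathbb C^2$ with
\[
\operatorname{dist}(s,(-\infty,s_*))<K,\qquad \operatorname{dist}(\eta,[-V-4,V+4])<\rho .
\]

\begin{lemma}[Existence]\label{lem:CK}
There is $\rho_0>0$ such that the following hold, for each $K$ and for $\delta$ sufficiently small.
\begin{itemize}
\item[(a)] Equation \eqref{E:polar} has a holomorphic solution $U^0$ on $\Sigma(K,\rho_0)$, with $s_*=\infty$, such that $U^0(s,0)=\Gamma(s)$ and $|U^0-\Gamma|\leq C\delta\m$.
\item[(b)] For each $\rho<\rho_0$ there are $\tilde\rho>0$ and $\tilde K$, independent of $K$, $\delta$ and $s_*$, with this property. Let $s_*<\infty$ and $\tilde K<K_1<K-2$, and let $F$ be holomorphic and $O(\m)$ on $\Sigma(K_1,\rho)$. Then the linearization of \eqref{E:polar} about $U^0$, with right side $F$, has a holomorphic solution that is $O(\m)$ on $\Sigma(K_1-\tilde K,\tilde\rho)$.
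\end{itemize}
In \textup{(b)} the smallness of $\delta$ may depend on $\rho$. Real data give real solutions.
\end{lemma}

The proof is in Appendix~\ref{app:CK}.

\subsection{Approximate solutions of the BBM equation}
We use the two-scale expansion of Luke \cite{Luke}.

\begin{lemma}[Approximate solutions]\label{lem:wkb}
There are real functions $\U(\theta,s,\eta)$, $k(s,\eta)$ and $\omega(s,\eta)$ for $s\leq s_1+2$ and $|\eta|\leq V+4$, with $\U$ periodic in $\theta$, which are polynomials in $\eps$ and have these properties.
\begin{itemize}
\item[(i)] Their terms of order zero are the profile, wave number and frequency at $U^0$. Their other coefficients are $O(\m)$, with all derivatives.
\item[(ii)] $k_T+\omega_X=0$.
\item[(iii)] Let $\Theta_X=k$ and $\Theta_T=-\omega$, with $\Theta=0$ at $(s,\eta)=(s_1,0)$. Then
\[
u^a=\U(\Theta/\eps,s,\eta),\qquad (X,T)=\eps(x,t),
\]
satisfies \eqref{E:bbm} up to an error that is $O(\eps^n)$, with all derivatives.
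\end{itemize}
\end{lemma}

\begin{proof}
Under (ii), the operators $D_x=k\partial_\theta+\eps\partial_X$ and $D_t=-\omega\partial_\theta+\eps\partial_T$ commute. The error is $E=(1-D_x^2)D_t\U+\U D_x\U$, and
\begin{align*}
E&=D_t\U+D_x(\tfrac12\U^2-D_xD_t\U),\\
\U E&=\tfrac12D_t(\U^2+(D_x\U)^2)+D_x(\tfrac13\U^3-\U D_xD_t\U).
\end{align*}
Hence $\langle E\rangle=\eps\mathcal W_1$ and $\langle\U E\rangle=\eps\mathcal W_2$, where $\mathcal W_1,\mathcal W_2$ are divergences in $(X,T)$. At $\eps=0$, and for $\U=\phi(\cdot;U)$, they are the last two expressions in \eqref{E:avg}.

Suppose that (i) and (ii) hold and that $E,\mathcal W_1,\mathcal W_2=O(\eps^j)$. For $j=1$ this is achieved by $U^0$. The coefficient $E_j$ of $\eps^j$ in $E$ is then orthogonal to $1$ and $\phi(\cdot;U^0)$. By Lemma~\ref{lem:nondeg} we may solve $k\partial_\theta Lv=E_j$, where $k$ and $L$ are taken at $U^0$, using a right inverse that is analytic in $U^0$. Add to $(\U,k,\omega)$ the correction
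\[
\eps^j\big(v+d\phi\cdot U^j,\ dk\cdot U^j,\ d\omega\cdot U^j\big).
\]
The terms in $U^j$ are tangent to the family of traveling waves, so they do not affect $E_j$. Thus $E=O(\eps^{j+1})$.

The requirements that (ii) persist and that $\mathcal W_1,\mathcal W_2=O(\eps^{j+1})$ form the linearization of \eqref{E:avg} about $U^0$, with unknown $U^j$ and a known source. The source is a divergence in $(X,T)$ of terms, each of which contains an earlier correction, or $v$, or a slow derivative of $U^0$. Written in the form \eqref{E:polar}, it is therefore holomorphic and $O(\m)$. Lemma~\ref{lem:CK}(b), with $s_*=s_1+2$, provides $U^j$. The total loss of domain in $n$ steps is independent of $K$ and $\delta$, so we may choose $K$ in advance.
\end{proof}

We shall work in the regions
\begin{align*}
\D&=\{\log\eps<s<s_1,\ |\eta|<V+2\},\\
\D_1&=\{\log\eps-1<s<s_1+1,\ |\eta|<V+3\}
\end{align*}
of the $(x,t)$ plane. They are truncated cones of diameter $O(\eps^{-2})$. At the level $s$, a unit of $\eta$ corresponds to the distance $e^{-s}/\eps$.

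\section{An estimate for the adjoint linearized equation}\label{sec:estimate}

\begin{proposition}\label{prop:est}
If $n$ is large and $\delta,\eps$ are small, then
\[
\|w\|_{L^2_tH^2_x}\leq\eps^{-C}\|(1-\partial_x^2)w_t+u^aw_x\|_{L^2}\qquad\text{for all } w\in C_c^\infty(\D).
\]
\end{proposition}

\subsection{The quadratic form}
In this section only, $t$ denotes the rescaled time $-e^{-s}/\eps$, so that the physical time derivative is $\kappa\partial_t$. Put
\[
q=u^a/\kappa,\qquad \varkappa=\kappa^{-1}\partial_t\kappa,\qquad \N=(1-\partial_x^2)\partial_t+q\partial_x .
\]
Then $\N u^a=O(\eps^n)$. Since $\kappa$ is bounded above and below on $\D_1$, it suffices to prove the estimate for $\N$. For compactly supported $w$, let
\begin{equation}\label{E:Q}
\begin{split}
\Q(w,\tilde w)&=-\iint(\N w)\tilde w_x\,dx\,dt\\
&=-\frac12\iint\big(w_t\tilde w_x+w_x\tilde w_t+w_{xt}\tilde w_{xx}+w_{xx}\tilde w_{xt}+2qw_x\tilde w_x\big)\,dx\,dt .
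\end{split}
\end{equation}

Both $1$ and, approximately, $u^a$ lie in the kernel of $\N$. To take advantage of this, we write $w=\gamma u^a+z$. Abbreviating $u^a$ to $u$, we have
\begin{equation}\label{E:comm}
\N(\gamma u)=\gamma\N u+\gamma_t(u-u_{xx})+\gamma_x(qu-2u_{xt})-\gamma_{xx}u_t-\gamma_{xt}u_x-(\gamma_{xt}u)_x .
\end{equation}
Moreover, in the symmetric integrand of $\Q(\gamma u,\tilde\gamma u)-\Q(u,\gamma\tilde\gamma u)$, every term in which $\gamma$ or $\tilde\gamma$ is undifferentiated cancels, by Leibniz's rule.

From now on we use the coordinates $(\theta,t)$, where $\theta=\Theta/\eps$. The operators $\partial_x$ and $\partial_t$ become $k\partial_\theta$ and $\partial_t-\kappa^{-1}\omega\partial_\theta$. On $\D_1$,
\[
|\theta|\leq C|t|,\qquad |\nabla s|+|\nabla\eta|\leq C/|t|,
\]
with $C$ independent of $\delta$ and $\eps$. Call a function \emph{small} if it equals $f(\theta,s,\eta)$, where $f$ is periodic in $\theta$ and is bounded by $C\delta$ together with its derivatives up to a fixed high order. A small function $f$ satisfies
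\begin{equation}\label{E:small}
|f|+|t||\partial_tf|+|t||f(\theta+2\pi,t)-f(\theta,t)|\leq C\delta .
\end{equation}
By Lemmas~\ref{lem:CK} and~\ref{lem:wkb}, the functions $q-\phi_0$, $k-k_0$, $\kappa^{-1}\omega-\omega_0$ and $t\varkappa$ are small.

Put $\alpha=\kappa\gamma$. We say that the pair $\w=(\alpha,z)$ represents $w=\alpha q+z$. Let
\[
\J f=(f_\theta,f_t,f_{\theta\theta},f_{\theta t}),\qquad \|\w\|=\|\J\w\|_{L^2},\qquad
\J_\kappa\w=\big(\kappa\J(\alpha/\kappa),\J z\big).
\]
Thus $\J_\kappa\w=\J\w-\varkappa\mathbf E\w$, where the nonzero entries of $\mathbf E\w$ are $\alpha$ and $\alpha_\theta$. For $\w$ supported in $\D_1$, Hardy's inequality $\|\alpha/t\|_{L^2}\leq2\|\alpha_t\|_{L^2}$ gives
\begin{equation}\label{E:hardy}
\|\varkappa\mathbf E\w\|_{L^2}\leq C\delta\|\w\| .
\end{equation}
By \eqref{E:Q}, \eqref{E:comm} and the cancellation just noted,
\begin{align}
\Q(w,\tilde w)&=\iint\mathbf C\,\J_\kappa\w\cdot\J_\kappa\tilde\w\,d\theta\,dt+\cdots,\label{E:jetQ}\\
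\N w&=\mathbf c_1\cdot\J_\kappa\w+\partial_\theta(\mathbf c_2\cdot\J_\kappa\w)+\cdots,\label{E:jetN}
\end{align}
where $\mathbf C$ is symmetric. The omitted terms contain the factor $\N u^a=O(\eps^n)$, multiplied by the pairs and their first $\theta$-derivatives. In every use below, those are bounded by $\eps^{-C}$ times the relevant norms. For large $n$ the omitted terms are therefore smaller than the $O(\delta)$ errors, and we do not mention them again.

For the unmodulated wave, $q=\phi_0$ and $\kappa=1$, the same formulas hold exactly on all of $\R^2$. They define $\Q_0(\w,\tilde\w)$ and $\N_0$, whose coefficients are periodic in $\theta$ and independent of $t$. The coefficients $\mathbf C,\mathbf c_1,\mathbf c_2$ differ from the unmodulated ones by small functions.

\subsection{The unmodulated wave}
A function has many representing pairs, and we single out one. Choose $\varrho\in C_c^\infty(\R^2)$ whose Fourier transform is $1$ at the origin and $0$ at $(j,0)$ for all integers $j\neq0$. Let
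\[
\alpha_w=\frac{\varrho*(w\cos\theta)}{\langle\phi_0\cos\theta\rangle},\qquad
\|f\|_+^2=\|f\|_{L^2}^2+\|\J f\|_{L^2}^2 .
\]
Our multiplier has the form
\begin{equation}\label{E:A}
\A=\tfrac12(\theta M_1+M_1\theta+tM_2+M_2t),\qquad M_1=\partial_t\mathcal S_1,\quad M_2=\partial_t(\mathcal S_2-1).
\end{equation}
Here each $\mathcal S_j$ is convolution with a real, even measure, carried by finitely many of the lines $\theta\in2\pi\mathbb Z$ and having $C_c^\infty$ densities in $t$. The operators $M_j$ and $\A$ are skew-symmetric and commute with $2\pi$-periodic functions of $\theta$. They enlarge supports by a bounded distance.

\begin{lemma}[Positive commutator]\label{lem:mourre}
There are $\A$ as in \eqref{E:A} and $c_1,C_1>0$ such that, for all $\w\in C_c^\infty(\R^2)^2$ and $w=\alpha\phi_0+z$,
\begin{equation}\label{E:mourre}
c_1\|\w\|^2\leq\Q_0(\w,\A\w)+C_1\Big(\|\Q_0(\w,\cdot)\|_*^2+\|\N_0w\|_{L^2_tH^{-1}_\theta}^2+\|\alpha-\alpha_w\|_+^2\Big).
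\end{equation}
Here $\|\cdot\|_*$ is the norm dual to $\|\cdot\|$.
\end{lemma}

\begin{proof}
We drop the subscripts from $\phi_0$ and $k_0$. Let $\w^\circ=(\alpha_w,w-\alpha_w\phi)$. Then $\|\w-\w^\circ\|\leq C\|\alpha-\alpha_w\|_+$, and the first three terms on the right side of \eqref{E:mourre} depend only on $w$. So it suffices to bound $\|\w^\circ\|^2$ by those three terms.

Decompose into Bloch waves $e^{i(\xi\theta+\tau t)}w(\theta)$, with $w$ periodic and $\zeta=(\xi,\tau)\in(\R/\mathbb Z)\times\R$. Put $p=k(\xi-i\partial_\theta)$ and $L_\xi=c(1+p^2)-\phi$. In the fiber at $\zeta$,
\[
\N_0(\zeta)=i\big((1+p^2)\tau-L_\xi p\big),
\]
and $k\Q_0$ is the form of the self-adjoint operator
\[
P(\zeta)=ip\,\N_0(\zeta)=pL_\xi p-\tau p(1+p^2).
\]
We write $\|\cdot\|_\zeta$ for the fiber of the norm $\|\J\cdot\|_{L^2}$, and $(\cdot,\cdot)$ for the inner product over a period. If $M_j$ has symbol $i\tau\sigma_j(\zeta)$, then $2k\Q_0(\w,\A\w)$ is the form of the commutator $[P,\A]$. Its fiber is
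\[
\mathcal V_{\sg}(w)=\tau\big(\sg\cdot\nabla_\zeta P\,w,w\big),\qquad \sg=(\sigma_1,\sigma_2).
\]
We claim that every $\zeta$, as well as $|\tau|=\infty$, has a neighborhood on which
\begin{equation}\label{E:fiber}
c_2\|\w^\circ\|_\zeta^2\leq\mathcal V_{\sg}(w)+C_2\big(\|\Q_0(\w,\cdot)\|_{*,\zeta}^2+\|\N_0(\zeta)w\|_{H^{-1}}^2\big)
\end{equation}
holds for some constant vector $\sg$ and some $c_2,C_2>0$.

Outside any neighborhood of $\zeta=0$ we have $\|\w^\circ\|_\zeta\leq C\|w\|_\zeta$, so there it suffices to bound $\|w\|_\zeta$. Note also that $\N_0(\zeta):H^2\to H^{-1}$ is Fredholm and that $\mathcal V_{\sg}$ is bounded on $H^2$. Hence, at a point $\zeta\neq0$, it suffices that
\begin{equation}\label{E:kernel}
\mathcal V_{\sg}\ \text{be positive definite on}\ \ker\N_0(\zeta).
\end{equation}
The resulting bound for $\|w\|_\zeta$ persists under small changes of $\zeta$ and $a$.

\smallskip\noindent\emph{Step 1: large $|\tau|$.}
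Take $\sg=(0,-1)$, so that $\mathcal V_{\sg}=(\tau p(1+p^2)w,w)$. We have
\[
\|(1+p^2)^{1/2}(\tau-cp)w\|_{L^2}\leq C\big(\|\N_0w\|_{H^{-1}}+\|w\|_{L^2}\big).
\]
For large $C$, the quadratic form $\tau p+C(\tau-cp)^2$ is positive definite in $(p,\tau)$. This gives \eqref{E:fiber} for $|\tau|\geq\tau_0$, with $\tau_0$ independent of small $a$.

\smallskip\noindent\emph{Step 2: small $\zeta\neq0$.}
At $a=0$,
\[
P=p(1+p^2)(F(p)-\tau),\qquad F(p)=cp-\Omega(p),\qquad c=\frac1{1+k^2}.
\]
For small $(\zeta,a)$, let $\Delta(\xi,\tau,a)$ be the determinant of the Schur complement of $P$ on the span of $1,e^{\pm i\theta}$. It is analytic, and it vanishes at $\xi=0$ because $P(0,\tau)1=0$. At $\xi=a=0$, the quotient $\Delta/\xi$ is a nonzero multiple of $\tau^3$. By Weierstrass preparation, $\Delta$ is the product of $\xi$, a unit, and a monic cubic in $\tau$.

For $\xi\neq0$, the equation $Pw=0$ is the eigenvalue problem of Theorem~\ref{thm:HP}, with eigenfunction $pw$ and eigenvalue $i\tau$. So the roots of the cubic are $\xi(\mu_j+O(\xi))$ for each small $a\neq0$. Its coefficients are therefore divisible by the corresponding powers of $\xi$, and
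\begin{equation}\label{E:Delta}
\Delta=(\text{unit})\cdot\xi^4\,d(\tau/\xi,\xi,a).
\end{equation}
Here $d(\mu,\xi,a)$ is a real monic cubic in $\mu$, analytic in $(\xi,a)$. It is even in $\xi$, because $P(-\zeta)$ is the complex conjugate of $P(\zeta)$. At $a=0$ its roots are
\[
k(c-1)+O(\xi^2),\qquad k(c-\Omega'(k))\pm\tfrac12k^2\Omega''(k)\xi+O(\xi^2).
\]
Their limits are nonzero, the first differs from the other two, and $\Omega''(k)\neq0$. So the discriminant of $d$, as a function of $\xi^2$, has a nonzero derivative for all small $(\xi,a)$. At a double root with $\xi\neq0$, it follows that $\partial_\xi d\neq0$.

We conclude that $\tau\neq0$ and $\nabla_\zeta\Delta\neq0$ at every real zero $\zeta\neq0$ of $\Delta$, including those with $\xi=0$. This holds in a neighborhood of the origin that does not depend on $a$. At such a zero, $\ker P$ is spanned by a single $w$, and $(\nabla_\zeta P\,w,w)\neq0$. Since $\ker\N_0\subset\ker P$, condition \eqref{E:kernel} holds for a suitable $\sg$.

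\smallskip\noindent\emph{Step 3: the remaining compact set of $\zeta\neq0$.}
By compactness, it suffices to check \eqref{E:kernel} at $a=0$. The kernel is then spanned by the Fourier modes with $p\in k(\mathbb Z+\xi)$ and $F(p)=\tau$. The form $\mathcal V_{\sg}$ is diagonal on it, with entries
\begin{equation}\label{E:normals}
\tau p(1+p^2)\,\sg\cdot(kF'(p),-1).
\end{equation}
The function $F$ is odd, negative on $(0,k)$, and positive and increasing on $(k,\infty)$. If $\tau=0$, the kernel is trivial because $\xi\neq0$. Otherwise we may assume that $\tau<0$. Then one root of $F(p)=\tau$ lies below $-k$, and any others lie in $(0,k)$. Hence the kernel has dimension at most two. If the dimension is one, a suitable $\sg$ exists by \eqref{E:normals}.

If it is two, the modes are $p\in(0,k)$ and $p-jk$, with $j\geq2$. A suitable $\sg$ exists unless $F'(p)=F'(p-jk)$. With $Y=1+p(jk-p)$, the equation $F(p)=F(p-jk)$ reads
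\[
\Omega(p)+\Omega(jk-p)=\frac{jkY}{j^2k^2+(Y-2)^2}=\frac{jk}{1+k^2}.
\]
Equality of the derivatives means that the left side is stationary in $p$. Since $dY/dp\neq0$, this gives $Y^2=j^2k^2+4$, and then $2Y=k^2+5$. Hence $k+3/k=2\sqrt{j^2-1}$. For $k>\sqrt3$ this forces $j\geq3$ and $k=k_j$, which we have excluded.

\smallskip\noindent\emph{Step 4: a neighborhood of $\zeta=0$.}
Now $a$ is fixed. By Lemma~\ref{lem:nondeg}, $\ker P(0)$ is spanned by $1$ and $\phi$. For small $\zeta$, write uniquely $w=\Pi(\zeta)\mathbf e+r$. Here $\mathbf e\in\mathbb C^2$, the function $r$ is orthogonal to $1$ and $\phi$, and
\[
\Pi(\zeta)\mathbf e=e_1+e_2\phi+O(|\zeta||\mathbf e|).
\]
The correction is orthogonal to $1$ and $\phi$, and is chosen so that $P\Pi\mathbf e$ is a combination of $1$ and $\phi$. Then
\[
(Pw,\tilde w)=(S(\zeta)\mathbf e)\cdot\overline{\tilde{\mathbf e}}+(Pr,\tilde r),
\]
where $S$ is a Hermitian $2\times2$ matrix.

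By the choice of $\varrho$, we have $\alpha_w=e_2+O(|\zeta||\mathbf e|+\|r\|_{H^2})$ in $H^2$. A constant has norm $O(|\zeta|)$ in $\|\cdot\|_\zeta$. Therefore
\[
\|\w^\circ\|_\zeta\leq C(|\zeta||\mathbf e|+\|r\|_{H^2}).
\]
It follows from \eqref{E:jetQ} that $S=S^{(2)}+O(|\zeta|^3)$, where $S^{(2)}$ is homogeneous of degree two. Testing with $\tilde r$ and with $\Pi\tilde{\mathbf e}$, we obtain
\[
\|r\|_{H^2}+|\zeta|^{-1}|S\mathbf e|\leq C\|\Q_0(\w,\cdot)\|_{*,\zeta}.
\]
Since $\nabla_\zeta\Pi\mathbf e$ is orthogonal to $1$ and $\phi$, we also have
\[
\mathcal V_{\sg}(w)=\tau(\sg\cdot\nabla S\,\mathbf e)\cdot\overline{\mathbf e}+O\big(\|r\|_{H^2}(|\zeta||\mathbf e|+\|r\|_{H^2})\big).
\]

Near the origin, $\det S$ is a unit times $\Delta$. By \eqref{E:Delta}, $\det S^{(2)}$ is thus a nonzero multiple of $\xi\prod_j(\tau-\mu_j\xi)$. It has exactly two real lines of zeros, both simple, and $\tau\neq0$ on both away from the origin. On each line, $\ker S^{(2)}$ is spanned by one vector $\mathbf e$, and $\tau(\nabla S^{(2)}\mathbf e)\cdot\overline{\mathbf e}$ is a nonzero normal to the line, even in $\zeta$. The two normals are independent, so some $\sg$ has a positive product with both. Then the matrix $\tau\sg\cdot\nabla S^{(2)}+C(S^{(2)})^2$ is positive definite on $|\zeta|=1$ for large $C$. By homogeneity, \eqref{E:fiber} follows for small $\zeta\neq0$. This proves the claim.

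\smallskip\noindent\emph{Step 5: patching.}
Inequality \eqref{E:fiber} is affine in $\sg$, and is preserved by $\zeta\mapsto-\zeta$ with complex conjugation. A partition of unity gives a smooth, even $\sg(\zeta)$, equal to $(0,-1)$ for large $|\tau|$, for which \eqref{E:fiber} holds in almost every fiber with uniform constants. Differentiating the fiber of \eqref{E:jetQ} in $\zeta$, at a fixed pair, shows that
\[
|\mathcal V_{\sg-\tilde\sg}(w)|\leq C(1+|\tau|)|\sg-\tilde\sg|\,\|\w^\circ\|_\zeta^2 .
\]
We may therefore truncate the convolution kernel of $\sg-(0,-1)$, to obtain operators as in \eqref{E:A}. Integration over $\zeta$ gives \eqref{E:mourre}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:est}}
Given $w\in C_c^\infty(\D)$, let
\[
\alpha=\frac{\varrho*(w\cos\theta)}{\varrho*(q\cos\theta)},\qquad z=w-\alpha q .
\]
Then $\w=(\alpha,z)$ and $\A\w$ are supported in $\D_1$. We apply \eqref{E:mourre} to $\w$, which represents $w_0=\alpha\phi_0+z$ for the unmodulated wave, and estimate the four terms on its right side. Below, unmarked norms of functions are $L^2$ norms.

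\emph{The last two terms.} With $f=(q-\phi_0)\cos\theta$, the definitions give
\[
\langle\phi_0\cos\theta\rangle(\alpha_{w_0}-\alpha)=\alpha\,(\varrho*f)-\varrho*(f\alpha).
\]
The right side is an integral of differences of $\alpha$ over bounded distances, with small coefficients. Hence $\|\alpha-\alpha_{w_0}\|_+\leq C\delta\|\w\|$. By \eqref{E:jetN} and \eqref{E:hardy},
\[
\|\N_0w_0\|_{L^2_tH^{-1}_\theta}\leq C\|\N w\|+C\delta\|\w\| .
\]

\emph{The dual norm.} Let $\tilde\w=(\tilde\alpha,\tilde z)$ be smooth, with $\|\tilde\w\|=1$. After subtracting constants, Poincar\'e's inequality gives $\|\tilde\w\|_{L^2(\D_1)}\leq\eps^{-C}$. Let $\bar\alpha(t)$ be the mean of $\tilde\alpha$ over the section of $\D_1$ at time $t$. Solve $\kappa(g/\kappa)'=\varkappa\bar\alpha$ for $g(t)$, with zero initial value, and put $\hat\w=(\tilde\alpha+g,\tilde z)$. The nonzero entries of $\J_\kappa\hat\w-\J\tilde\w$ are $-\varkappa(\tilde\alpha-\bar\alpha)$ and $-\varkappa\tilde\alpha_\theta$. Each section has length at most $C|t|$, and $|\varkappa|\leq C\delta/|t|$. Poincar\'e's inequality on the sections therefore yields
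\[
\|\J_\kappa\hat\w-\J\tilde\w\|_{L^2(\D_1)}\leq C\delta .
\]
If $\hat\w$ represents $\hat w$, then $\|\hat w_x\|_{L^2(\D_1)}\leq\eps^{-C}$. By \eqref{E:jetQ} and \eqref{E:Q},
\[
|\Q_0(\w,\tilde\w)|\leq|\Q(w,\hat w)|+C\delta\|\w\|\leq\eps^{-C}\|\N w\|+C\delta\|\w\| .
\]

\emph{The commutator.} Let $\A\w$ represent $w_1$. Since $\A$ contains one time derivative and no other, $\|\partial_xw_1\|\leq\eps^{-C}\|\w\|$. Thus $|\Q(w,w_1)|\leq\eps^{-C}\|\N w\|\|\w\|$. With $\mathbf C_0$ the unmodulated matrix, $\Q(w,w_1)-\Q_0(\w,\A\w)$ equals
\begin{equation}\label{E:diff}
\iint\Big((\mathbf C-\mathbf C_0)\J\w\cdot\J\A\w-\varkappa\mathbf C\mathbf E\w\cdot\J\A\w-\varkappa\mathbf C\J_\kappa\w\cdot\mathbf E\A\w\Big).
\end{equation}
We show that this is at most $C\delta\|\w\|^2$ in absolute value.

Write $(y_1,y_2)=(\theta,t)$, so that $|y_j|\leq C|t|$. Then $\A-\sum y_jM_j$ is a constant plus a convolution with a finite measure of compact support. Since $M_1$ is bounded on $L^2$,
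\[
\J\A\w=\sum_jy_jM_j\J\w+O(\|\w\|)\quad\text{in } L^2 .
\]
The remainder contributes $O(\delta\|\w\|^2)$ to \eqref{E:diff}.

In the first term of \eqref{E:diff}, the matrix $f_j=y_j(\mathbf C-\mathbf C_0)$ is symmetric and $M_j$ is skew. So its contribution is half that of the commutator $[f_j,M_j]$. By \eqref{E:small}, both $\partial_tf_j$ and the increment of $f_j$ over a period are $O(\delta)$. The commutator therefore has norm $O(\delta)$ on the functions in question.

In the second term, we integrate by parts the factor $\partial_t$ of $M_j$. Hardy's inequality gives $\|\partial_t(y_j\varkappa\mathbf C\mathbf E\w)\|\leq C\delta\|\w\|$. In the third term, $\|\varkappa\mathbf E\A\w\|\leq C\delta\|\w\|$, because $y_j\varkappa=O(\delta)$ and $\|\partial_t\mathbf E\w\|\leq\|\w\|$, and by Hardy's inequality once more.

Altogether, \eqref{E:mourre} gives
\[
c_1\|\w\|^2\leq C\delta\|\w\|^2+\eps^{-C}\big(\|\N w\|\|\w\|+\|\N w\|^2\big).
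\]
For small $\delta$, this implies $\|\w\|\leq\eps^{-C}\|\N w\|$. Finally, $\|w\|_{L^2_tH^2_x}\leq\eps^{-C}\|\w\|$ by Poincar\'e's inequality. \qed

\section{Exact solutions}\label{sec:proof}

We return to physical time, and write \eqref{E:bbm} as $u_t+\frac12\partial_x\M(u^2)=0$. This is an ordinary differential equation for $v=u-\phi_0$ in $H^m(\R)$. The identity
\[
\frac{d}{dt}\|v\|_{H^1}^2=-\int(\partial_x\phi_0)v^2\,dx
\]
and the smoothing by $\partial_x\M$ show that solutions are global. The same identity holds over a period for subharmonic perturbations.

We need an approximate form of finite speed of propagation. Let
\[
|f|_{x_1}=\sup_xe^{-|x-x_1|/2}|f(x)| ,
\]
and note that $|\partial_x\M f|_{x_1}\leq2|f|_{x_1}$. Let $u_1$ solve the equation, let $u_2$ solve it with right side $h$, and suppose that $|u_1|,|u_2|\leq B$. Gronwall's inequality gives
\begin{equation}\label{E:speed}
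|(u_1-u_2)(t_1)|_{x_1}\leq e^{2B(t_1-t_0)}|(u_1-u_2)(t_0)|_{x_1}+\int_{t_0}^{t_1}e^{2B(t_1-t)}|h(t)|_{x_1}dt .
\end{equation}

\subsection{The linearized equation}
Let $I=(t_0,t_1)$ be the time interval on which $\log\eps<s<s_1$. Its length is at most $2\eps^{-2}$. Multiply $u^a$ by a smooth function of $\eta$, with values in $[0,1]$, that equals $1$ for $|\eta|\leq V+2$ and $0$ for $|\eta|\geq V+3$. Call the result $\bar u$, and put
\[
\mathcal Lv=v_t+\partial_x\M(\bar uv).
\]

\begin{lemma}[Solvability]\label{lem:solve}
There is a linear map $f\mapsto(v,h)$, defined on $L^2(I;H^m)$, such that $\mathcal Lv=f+h$, the function $h$ is supported in $\{|\eta|\geq V-1\}$, and
\[
\sup_I\|v\|_{H^m}+\|h\|_{L^2H^m}\leq\eps^{-C}\|f\|_{L^2H^m}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal O=\{|\eta|\geq V\}$. We first show that
\begin{equation}\label{E:obs}
\|g\|_{L^2}\leq\eps^{-C}\big(\|\mathcal L^*g\|_{L^2}+\|g\|_{L^2(\mathcal O)}\big),\qquad g\in C_c^\infty(I\times\R).
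\end{equation}
The function $w=\M g$ solves $(1-\partial_x^2)w_t+\bar uw_x=-\mathcal L^*g$. Apply Proposition~\ref{prop:est} to $\chi_1w$, where $\chi_1(\eta)$ equals $1$ for $|\eta|\leq V+1$ and is supported in $|\eta|<V+2$.

The commutator with $\chi_1$ is supported in $\{|\eta|\geq V+1\}$. It involves $w$, $w_x$, $w_{xx}$, $w_t$ and $w_{xt}$, where $w_t=-\M(\bar uw_x+\mathcal L^*g)$. Each of these is obtained from $g$ and $\mathcal L^*g$ by operators with exponentially decaying kernels. At each time, the distance from $\{|\eta|\geq V+1\}$ to the complement of $\mathcal O$ is at least $e^{-s_1}/\eps$. The commutator is therefore bounded by
\[
C\big(\|\mathcal L^*g\|_{L^2}+\|g\|_{L^2(\mathcal O)}\big)+O(\eps^\infty)\|g\|_{L^2}.
\]
Since $g=(1-\partial_x^2)(\chi_1w)$ outside $\mathcal O$, we obtain \eqref{E:obs}.

By duality, \eqref{E:obs} gives a linear map $f\mapsto(v_1,h_1)$ on $L^2(I\times\R)$, of norm at most $\eps^{-C}$, with $\mathcal Lv_1=f+h_1$ and $h_1$ supported in $\mathcal O$. To gain regularity, let $J$ be a compactly supported mollifier in $x$ at a scale $\ell<1$. Use on $L^2(I;H^m)$ the norm $\|f\|_\ell=\|(1-\ell^2\partial_x^2)^{m/2}f\|_{L^2}$, and put
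\[
v_2=\int_{t_0}^t(1-J)f,\qquad v=Jv_1+v_2,\qquad h=Jh_1 .
\]
Then
\[
\mathcal Lv=f+h+\partial_x\M\big([\bar u,J]v_1+\bar uv_2\big).
\]
All $x$-derivatives of $\bar u$ are bounded, so $\|[\bar u,J]v_1\|_\ell\leq C\ell\|v_1\|_{L^2}$. Since $\partial_x\M$ has order $-1$, and $1-J$ is $O(\ell)$ from $L^2$ to $H^{-1}$, we also have $\|\partial_x\M(\bar uv_2)\|_\ell\leq C\ell|I|\,\|f\|_\ell$. The error thus has norm at most $\ell\eps^{-C}\|f\|_\ell$. We take $\ell$ to be a high power of $\eps$ and remove the error by a Neumann series. This bounds $v$ and $h$ in $L^2H^m$. The equation then bounds $v_t$ in $L^2H^m$, and hence $\sup_I\|v\|_{H^m}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Lemma~\ref{lem:wkb} and the exponential decay of the kernel of $\M$,
\[
\bar u_t+\tfrac12\partial_x\M(\bar u^2)=f_0+h_0 ,
\]
where $\|f_0\|_{L^2H^m}\leq\eps^{n-C}$, $\|h_0\|_{L^2H^m}\leq\eps^{-C}$, and $h_0$ is supported in $\mathcal O$. Let $G$ be the map $f\mapsto v$ of Lemma~\ref{lem:solve}. For large $n$, the equation
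\[
v=-G\big(f_0+\tfrac12\partial_x\M(v^2)\big)
\]
has a solution with $\sup_I\|v\|_{H^m}\leq\eps$, by the contraction principle. Then $u^b=\bar u+v$ solves the equation with a right side $h$ that is supported in $\{|\eta|\geq V-1\}$ and satisfies $\|h\|_{L^2H^m}\leq\eps^{-C}$.

At $t=t_0$ we have $\m=\eps^4$. There the parameters of the modulated wave, and in particular $k$, are within $O(\eps^4)$ of those of $\phi_0$. The section of $\D$ has length $O(\eps^{-2})$, so on it the phase equals $k_0x+\text{constant}+O(\eps^2)$. Translate $x$ to remove the constant. On the section, $u^a-\phi_0(k_0x)$ and its $x$-derivatives are then $O(\eps^2)$. Hence
\[
v_0=\chi_1\big(u^b(\cdot,t_0)-\phi_0(k_0\cdot)\big)
\]
has compact support and $\|v_0\|_{H^m}\leq C\eps$. Let $u$ solve \eqref{E:bbm} with $u(\cdot,t_0)=\phi_0(k_0\cdot)+v_0$.

Suppose that $|u|\leq R$ on $I\times\R$. Since $\kappa\leq4R$, we may apply \eqref{E:speed} to $u$ and $u^b$ with $B=10R$. Let $(x_1,t_1)$ be the point $(s,\eta)=(s_1,0)$. At the level $s$, put $r=e^{-s}/\eps$. Then $t_1-t\leq2r$, because $\kappa\geq\frac12$. The support of $h(t)$ is at distance at least $(V-3)r$ from $x_1$, because $|\lambda_*|\leq2$. At $t=t_0$ the same is true of the support of $u-u^b$. Since $V=100R$,
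\[
e^{2B(t_1-t)}e^{-(V-3)r/2}\leq e^{-r}\leq\exp(-e^{-s_1}/\eps).
\]
So $u(x_1,t_1)-u^b(x_1,t_1)\to0$ as $\eps\to0$. On the other hand, as $\eps\to0$,
\[
u^b(x_1,t_1)=\kappa(s_1)\big(\phi_0(0)+O(\delta)\big)+o(1)>\tfrac32R .
\]
This is a contradiction. Thus $\|u(\cdot,t)\|_{L^\infty}>R$ for some $t\in I$. We translate $t_0$ to zero. By continuous dependence, $v_0$ may be replaced by a nearby element of $C_c^\infty(\R)$. \qed

\subsection{Proof of Corollary~\ref{cor:generic}}
Let $\mathcal G_R$ be the set of $v_0\in H^m$ for which $\|u(\cdot,t)\|_{L^\infty}>R$ at some $t>0$. It is open. To see that it is dense, take any $v_1\in C_c^\infty$. Take an arbitrarily small $v_0$ from Theorem~\ref{thm:main}, and a point $(x_1,t_1)$ at which its solution exceeds $R$ in modulus. The solutions with perturbations $v_0+v_1(\cdot+2\pi j/k)$ are bounded on $[0,t_1]$ uniformly in $j$, by the $H^1$ identity. By \eqref{E:speed}, they too exceed $R$ in modulus at $(x_1,t_1)$ for large $j$. Translating by $j$ periods, we find that $v_1+v_0(\cdot-2\pi j/k)\in\mathcal G_R$. Baire's theorem, applied to $\bigcap_{R\in\mathbb N}\mathcal G_R$, gives (i).

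For (ii), apply the same comparison to the $2\pi j/k$-periodic extension of $v_0$. \qed

\appendix

\section{Proof of Lemma~\ref{lem:whitham}}\label{app:curl}
Write \eqref{E:profile} as $\frac12\phi^2=c(1-k^2\partial_\theta^2)\phi+\mu$. Pair it with $1$, with $\phi$, and with the variation of $\phi$. Regarding $H$ as a function of $(\beta,k,N)$, we obtain
\begin{gather*}
H_\beta=\tfrac12\langle\phi^2\rangle,\qquad H_N=\omega,\qquad H_k=c(N-k\langle\phi'^2\rangle),\\
\beta H_\beta+kH_k+NH_N-H=\langle\tfrac13\phi^3-ck^2\phi'^2\rangle .
\end{gather*}
Thus \eqref{E:avg} takes the well-known Hamiltonian form \cite{Hayes,BMR}
\[
\beta_T+(H_\beta)_X=0,\qquad k_T+(H_N)_X=0,\qquad N_T+(H_k)_X=0 .
\]
Scaling shows that $H/\beta^3$ depends only on $(k,\nu)$, which gives \eqref{E:whitham}. From $H_N=\omega$ and \eqref{E:stokes},
\[
H=\frac{\beta^3}6+\beta\Omega N+\frac{\Omega_2N^2}{2\beta}+O(N^3),\qquad \Omega_2=\frac1{6(1+k^2)} .
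\]

Set $\beta=1$, $D=1-\Omega'$ and $g=\Omega/D=(1+k^2)/(k(3+k^2))$. At $N=0$ the characteristic speeds are $1,\Omega',\Omega'$. The double one splits as
\[
\lambda_\pm=\Omega'\pm\sqrt{\Omega''(\Omega_2-g\Omega)N}+O(N),
\]
where
\[
\Omega''=\frac{2k(k^2-3)}{(1+k^2)^3},\qquad \Omega_2-g\Omega=-\frac{3+5k^2}{6(1+k^2)(3+k^2)} .
\]
Hence $\lambda_\pm$ are not real for $k>\sqrt3$.

The left eigenvector $d\beta+\ell_1dk+\ell_2dN$ for $\lambda_0$ solves
\[
dH_\beta+\ell_1dH_N+\ell_2dH_k=\lambda_0(d\beta+\ell_1dk+\ell_2dN).
\]
Comparing powers of $N$ gives
\[
\lambda_0=1+\lambda_1N+O(N^2),\quad \ell_1=g'N+g_2N^2+O(N^3),\quad \ell_2=g+g_1N+O(N^2),
\]
where $\lambda_1=(g\Omega)'=-2k/(3+k^2)^2$ and
\begin{align*}
Dg_1&=(g\Omega_2)'-\Omega_2-g\lambda_1,\\
2Dg_2&=-\Omega_2'+2g'\Omega_2'+g\Omega_2''+2g_1\Omega''-2g'\lambda_1 .
\end{align*}
Since $dN=d\nu+2\nu\,db$ at $\beta=1$, we have $(\mathfrak p,\mathfrak q)=(\ell_1,\ell_2)/(1+2\nu\ell_2)$. Therefore $\partial_\nu\mathfrak p-\partial_k\mathfrak q=(2g_2-g_1')\nu+O(\nu^2)$. Finally,
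\[
g'=-\frac{3+k^4}{k^2(3+k^2)^2},\qquad g''=\frac{2(k^6-3k^4+9k^2+9)}{k^3(3+k^2)^3},
\]
and
\[
D(2g_2-g_1')=g_1\Omega''-g''\Omega_2+g\lambda_1'-g'\lambda_1=\frac{2k(5k^4-2k^2-15)}{3(1+k^2)^2(3+k^2)^3}.
\]
Dividing by $D=k^2(3+k^2)/(1+k^2)^2$ gives \eqref{E:curl}. \qed

\section{Proof of Lemma~\ref{lem:CK}}\label{app:CK}
We use the method of majorants, with $\eta$ as the evolution variable. The equation is Fuchsian at $\eta=0$; compare \cite{BG}.

Let $\mathbf R(s)$ be a holomorphic matrix of eigenvectors of $A(k_*,\nu_*)$. For real $s$, take its first column real and the other two conjugate. Write the unknown as $\Gamma+\mathbf RW$ in (a), and as $\mathbf RW$ in (b). Both equations take the form
\begin{equation}\label{E:CK}
W_s+(\Lambda(s)+\eta)W_\eta=G,\qquad G=F+BW+E(s,\eta,W)W_\eta .
\end{equation}
Here $\Lambda=\operatorname{diag}(0,\lambda_+-\lambda_0,\lambda_--\lambda_0)$ is within $C\delta$ of a constant matrix. The matrices $B$ and $E(s,\eta,0)$ are $O(\delta\m)$, the matrix $E$ is holomorphic for $W$ in a fixed neighborhood of zero, and $E(s,0,0)=0$.

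In (a), $F=-\mathbf R^{-1}\Gamma'=O(\delta\m)$, and its first component vanishes by the definition of $b_*$. In (b), $E$ does not depend on $W$. In that case, solve $\alpha'=F_1(s,0)+B_{11}(s,0)\alpha$ from $s=-\infty$, so that $\alpha=O(\m)$, and subtract $(\alpha,0,0)$ from $W$. In both cases we may thus assume that $F_1(s,0)=0$. We seek $W$ with $W(s,0)=0$.

For a real base point $\eta_0$ and a radius $\rho_1$, let
\[
\|f\|=\sum_{j,l\geq0}\frac{\rho_1^j}{(j+l)!}\sup_s\frac{|\partial_\eta^j\partial_s^lf(s,\eta_0)|}{\m(s)},
\]
where $s$ ranges over the current strip or half-strip. Since $\binom j{j_1}\binom l{l_1}\leq\binom{j+l}{j_1+l_1}$ and $\m\leq1$, this is an algebra norm. It is a module norm over the same norm without the weight $\m$. The operators $\int_{\eta_0}^\eta$ and $\partial_s\int_{\eta_0}^\eta$ have norm at most $\rho_1$.

A function of finite norm is holomorphic and at most $\|f\|\m$ for $|\eta-\eta_0|<\rho_1$. Conversely, suppose that $f$ is holomorphic and at most $\m$ for $|\eta-\eta_0|<2\rho_1$, with $s$ in a strip wider by $2$. Then $\|f\|\leq C$ by Cauchy's estimates.

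We solve for $Z=W_\eta$, first with $\eta_0=0$. For $i=2,3$, the number $\Lambda_i$ stays away from the real axis, and \eqref{E:CK} reads
\begin{equation}\label{E:Zi}
Z_i=(\Lambda_i+\eta)^{-1}(G_i-\partial_sW_i).
\end{equation}
The first component $G_1$ vanishes at $\eta=0$. Write $G_1=\eta\sum_j\tilde G_j(s)\eta^j$. The equation $(\partial_s+\eta\partial_\eta)W_1=G_1$ is then solved by
\begin{equation}\label{E:Z1}
Z_1=\sum_{j\geq0}(j+1)\eta^j\int_0^\infty e^{-(j+1)r}\tilde G_j(s-r)\,dr .
\end{equation}
Since $\m$ is nondecreasing in $\operatorname{Re}s$, we have $\|Z_1\|\leq\|G_1/\eta\|$. Moreover $\|W/\eta\|\leq\|Z\|$, and $\|E/\eta\|\leq C(\delta+\|Z\|)$.

Hence \eqref{E:Zi}--\eqref{E:Z1} is a fixed point problem whose Lipschitz constant is at most $C_0\rho_1+C\delta+C\|Z\|$, where $C_0$ depends only on the wave. The last term is absent in (b). Choose $\rho_1$ small, and then $\delta$ small. We obtain a solution, of norm $O(\delta)$ in (a).

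For real $\eta_0$ with $|\eta_0|\geq\rho_1/2$, the factor $(\Lambda_1+\eta)^{-1}=\eta^{-1}$ is bounded near $\eta_0$. So \eqref{E:Zi} applies to all three components. With a smaller fixed radius, the same contraction continues the solution from its value at $\eta_0$, at the cost of narrowing the strip by $2$. Finitely many steps cover $[-V-4,V+4]$. Their number and their radii do not depend on $K$, $\delta$ or $s_*$. In (a), we begin with a correspondingly wider strip. Uniqueness of the fixed points shows that real data give real solutions. \qed

\begin{thebibliography}{99}
\bibitem{AAS} N. Akhmediev, A. Ankiewicz and J. M. Soto-Crespo, \emph{Rogue waves and rational solutions of the nonlinear Schr\"odinger equation}, Phys. Rev. E 80 (2009), 026601.
\bibitem{BG} M. S. Baouendi and C. Goulaouic, \emph{Cauchy problems with characteristic initial hypersurface}, Comm. Pure Appl. Math. 26 (1973).
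\bibitem{BBM} T. B. Benjamin, J. L. Bona and J. J. Mahony, \emph{Model equations for long waves in nonlinear dispersive systems}, Philos. Trans. Roy. Soc. London Ser. A 272 (1972).
\bibitem{BF} T. B. Benjamin and J. E. Feir, \emph{The disintegration of wave trains on deep water}, J. Fluid Mech. 27 (1967).
\bibitem{BMR} S. Benzoni-Gavage, C. Mietka and L. M. Rodrigues, \emph{Modulated equations of Hamiltonian PDEs and dispersive shocks}, Nonlinearity 34 (2021).
\bibitem{BMV} M. Berti, A. Maspero and P. Ventura, \emph{Full description of Benjamin--Feir instability of Stokes waves in deep water}, Invent. Math. 230 (2022).
\bibitem{BLM} D. Bilman, L. Ling and P. D. Miller, \emph{Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy}, Duke Math. J. 169 (2020).
\bibitem{BiM} G. Biondini and D. Mantzavinos, \emph{Long-time asymptotics for the focusing nonlinear Schr\"odinger equation with nonzero boundary conditions at infinity and asymptotic stage of modulational instability}, Comm. Pure Appl. Math. 70 (2017).
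\bibitem{BKS} T. J. Bridges, A. Kostianko and G. Schneider, \emph{A proof of validity for multiphase Whitham modulation theory}, arXiv:2003.10732.
\bibitem{BKZ} T. J. Bridges, A. Kostianko and S. Zelik, \emph{Validity of the hyperbolic Whitham modulation equations in Sobolev spaces}, arXiv:2005.10564.
\bibitem{BrM} T. J. Bridges and A. Mielke, \emph{A proof of the Benjamin--Feir instability}, Arch. Ration. Mech. Anal. 133 (1995).
\bibitem{BdR} E. Bukieda and B. de Rijk, \emph{Nonlinear stability of periodic waves in the Korteweg--de Vries equation under localized perturbations}, arXiv:2607.08401.
\bibitem{CS} G. Chen and Q. Su, \emph{Nonlinear modulational instability of the Stokes waves in 2D full water waves}, Comm. Math. Phys. 402 (2023).
\bibitem{DH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier integral operators II}, Acta Math. 128 (1972).
\bibitem{DS} W.-P. D\"ull and G. Schneider, \emph{Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation}, J. Nonlinear Sci. 19 (2009).
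\bibitem{GN} C. G\'erard and F. Nier, \emph{The Mourre theory for analytically fibered operators}, J. Funct. Anal. 152 (1998).
\bibitem{Hani} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).
\bibitem{Haragus} M. Haragus, \emph{Stability of periodic waves for the generalized BBM equation}, Rev. Roumaine Math. Pures Appl. 53 (2008).
\bibitem{Hayes} W. D. Hayes, \emph{Group velocity and nonlinear dispersive wave propagation}, Proc. Roy. Soc. London Ser. A 332 (1973).
\bibitem{HP} V. M. Hur and A. K. Pandey, \emph{Modulational instability in nonlinear nonlocal equations of regularized long wave type}, Phys. D 325 (2016); arXiv:1510.04717.
\bibitem{JLL} J. Jin, S. Liao and Z. Lin, \emph{Nonlinear modulational instability of dispersive PDE models}, Arch. Ration. Mech. Anal. 231 (2019).
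\bibitem{Johnson} M. A. Johnson, \emph{On the stability of periodic solutions of the generalized Benjamin--Bona--Mahony equation}, Phys. D 239 (2010).
\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{A nonlinear instability for $3\times3$ systems of conservation laws}, Comm. Math. Phys. 162 (1994).
\bibitem{KP} C. Kharif and E. Pelinovsky, \emph{Physical mechanisms of the rogue wave phenomenon}, Eur. J. Mech. B Fluids 22 (2003).
\bibitem{LYRF} B. M. Lake, H. C. Yuen, H. Rungaldier and W. E. Ferguson, \emph{Nonlinear deep-water waves: theory and experiment. Part 2}, J. Fluid Mech. 83 (1977).
\bibitem{Luke} J. C. Luke, \emph{A perturbation method for nonlinear dispersive wave problems}, Proc. Roy. Soc. London Ser. A 292 (1966).
\bibitem{Mourre} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).
\bibitem{NS} H. Q. Nguyen and W. A. Strauss, \emph{Proof of modulational instability of Stokes waves in deep water}, Comm. Pure Appl. Math. 76 (2023).
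\bibitem{Whitham} G. B. Whitham, \emph{Non-linear dispersive waves}, Proc. Roy. Soc. London Ser. A 283 (1965).
\end{thebibliography}

\end{document}
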